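\documentclass[12pt]{article}
\usepackage[total={6in,9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\vol}{vol}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}

\begin{document}
\title{Linear arboricity of graphs of polylogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Linear Arboricity Conjecture of Akiyama, Exoo and Harary asks for a partition of the edges of every graph $G$ into $\lceil(\Delta(G)+1)/2\rceil$ linear forests. We prove it for all large $n$-vertex graphs with $\Delta(G)\ge(\log n)^C$, where $C$ is an absolute constant. Nothing is assumed about minimum degree, regularity or expansion.
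\end{abstract}

\section{Introduction}

Graphs are finite and simple unless we call them multigraphs. A \emph{linear forest} is a graph whose components are paths, and the \emph{linear arboricity} $\la(G)$ is the least number of linear forests that partition $E(G)$. Counting edges shows that a $\Delta$-regular graph needs at least $\lceil(\Delta+1)/2\rceil$ of them. Akiyama, Exoo and Harary~\cite{AEH} predicted in 1980 that no graph needs more.

\begin{conj}[Linear Arboricity Conjecture]\label{conj}
If $G$ has maximum degree $\Delta$, then $\la(G)\le\lceil(\Delta+1)/2\rceil$.
\end{conj}

Alon~\cite{Alon} proved that $\la(G)\le(1+o(1))\Delta/2$. His error term was reduced by Alon and Spencer~\cite{AS}, by Ferber, Fox and Jain~\cite{FFJ}, and by Lang and Postle~\cite{LP}, who reached $O(\sqrt\Delta\log^4\Delta)$. In the range of degrees considered here, the best published bound is due to Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser.

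\begin{thm}[\cite{CDGHMM}]\label{thm:log}
Every $n$-vertex graph $G$ satisfies $\la(G)\le\Delta(G)/2+O(\log n)$.
\end{thm}

For large degrees, the exact bound has been obtained under structural hypotheses. Glock, K\"uhn and Osthus~\cite{GKO} proved it for dense random graphs and for large regular graphs of degree at least $\lfloor(n-1)/2\rfloor$. Dragani\'c and Krivelevich~\cite{DK} completed the case of binomial random graphs. Gao and Shan~\cite{GS} proved it for robust expanders of linear minimum degree. The dense results rest on the following theorem of K\"uhn and Osthus. A digraph on $N$ vertices is a \emph{robust $(\nu,\tau)$-outexpander} if, for every set $S$ with $\tau N\le|S|\le(1-\tau)N$, at least $|S|+\nu N$ vertices have at least $\nu N$ inneighbors in $S$.

\begin{thm}[\cite{KO}]\label{thm:KO}
Given $\alpha>0$, there is $\tau>0$ such that the following holds for all $\nu>0$ and all sufficiently large $N$. Every regular robust $(\nu,\tau)$-outexpander on $N$ vertices of degree at least $\alpha N$ decomposes into directed Hamilton cycles.
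\end{thm}

We remove the structural hypotheses and replace linear degree by polylogarithmic degree.

\begin{thm}\label{thm:main}
There are constants $C$ and $n_0$ such that every graph $G$ on $n\ge n_0$ vertices with $\Delta(G)\ge(\log n)^C$ satisfies $\la(G)\le\lceil(\Delta(G)+1)/2\rceil$.
\end{thm}

In this range the error term of Theorem~\ref{thm:log} therefore disappears. For large $n$, Theorem~\ref{thm:main} also contains the theorem of Gao and Shan. Together with the trivial lower bounds it gives the following.

\begin{coro}
Let $G$ have $n\ge n_0$ vertices and maximum degree $\Delta\ge(\log n)^C$. If $G$ is regular or $\Delta$ is odd, then $\la(G)=\lceil(\Delta+1)/2\rceil$.
\end{coro}

We do not settle Conjecture~\ref{conj} for smaller degrees, since the proof takes union bounds over all vertices. We make no attempt to optimize $C$.

The proof runs as follows. Let $G$ be $(2k+1)$-regular. We set aside an almost perfect matching $M$ and color the other edges with $k$ colors, each of maximum degree two. We arrange that monochromatic cycles have more than $(2+\ve)k$ edges, apart from a few negligible families. One edge from each cycle can then be added to $M$ without creating a cycle or a vertex of degree three. Cycles of this length cannot exist inside an almost isolated, almost complete subgraph. Such subgraphs are colored last, using Theorem~\ref{thm:KO}.

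The main difficulty is that $G$ may contain many dense pieces joined by very few edges. Each color must be balanced across every such cut, up to an error which is on average much less than one edge. We achieve this by perturbing a fractional perfect matching at random and correcting it with an electrical flow that is allowed to leak slightly (Lemmas~\ref{lem:star} and~\ref{lem:plant}).

Several ingredients are adapted from earlier work. Random layers go back to Alon's work on this problem~\cite{Alon,AS}. Lemma~\ref{lem:round} is a bitwise form of dependent rounding~\cite{Doerr,GKPS}. Lemma~\ref{lem:ham} is a weighted, directed relative of the Hamiltonicity theorems of Brada\v c and Janzer~\cite{BJ} and M\"uyesser~\cite{Mu}. Its switches resemble the comparators of~\cite{HMMP} and the cycle switchers of~\cite{KO}. Absorbing a leftover into a reserved subgraph, and treating exceptional vertices before applying Theorem~\ref{thm:KO}, are ideas from~\cite{KO,CKLOT}.

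Section~2 contains the tools. In Section~3 we deduce Theorem~\ref{thm:main} from two statements, which are proved in Sections~4 and~5.

\section{Notation and Preliminaries}

Throughout, $n$ is large and $\kappa=\lceil(\log n)^2\rceil$. Fix absolute constants $0<\ve_0\ll\ve\ll z\ll1$. Write $a\prec b$ if $b\ge a^c$ for a sufficiently large absolute constant $c$. We use parameters
\[
\kappa\prec T\prec 1/\ve_1\prec1/\ve_2\prec1/\theta\prec1/\eta\prec\ell\prec t\prec m'\prec s\prec m\prec k\le n,
\]
of which all except $k$ are fixed integer powers of $\kappa$. Implied constants may depend on $z,\ve,\ve_0$, except in Section~5.

Each vertex $v$ of a digraph has two \emph{copies} $v^+$ and $v^-$. We view an arc $uv$ as an edge joining $u^+$ to $v^-$. A \emph{weighting} $x$ gives nonnegative weights to the arcs, and also to one \emph{slack edge} at each copy; a slack edge has only one end. We write $x(c)$ for the total weight at the copy $c$, and call $x$ \emph{exact} if $x(c)=1$ for all $c$. When we speak of $x$ as a matrix, we mean its arc weights. The \emph{weight of a vertex set $U$ at $c$} is the weight of the arcs joining $c$ to copies of vertices of $U$. The set $U$ is \emph{$\alpha$-sparse} if its weight at every copy is at most $\alpha$.

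For a matrix $A$, let $\|A\|$ be its operator norm, $\sigma_2(A)$ its second singular value, and $\|A\|_1$ the largest $\ell_1$-norm of a row or column. The square of $\|A\|$ is at most the product of the largest row norm and the largest column norm in $\ell_1$. In particular $\|A\|\le\|A\|_1$.

\subsection{Concentration, rounding and matchings}

An event holds \emph{whp} if it fails with probability $n^{-\omega(1)}$. We impose polynomially many such events without comment. Their failure has a negligible effect on all expectations below.

We use Freedman's inequality, for scalars and for matrices of polynomial dimension~\cite{Tropp}. If a martingale has differences of norm at most $R$ and predictable quadratic variation of norm at most $\sigma^2$, then whp it moves by at most $\kappa(\sigma+R)$. Consequently, a sum of positive semidefinite terms of norm at most $R$, whose conditional means add up to norm at most $\mu$, whp has norm at most $2\mu+O(\kappa^2R)$. Bounds for random subsets with independent elements extend to uniformly random subsets of a given size, by conditioning on the size.

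\begin{lem}\label{lem:round}
Let $y$ be nonnegative weights on the edges of a bipartite graph of polynomial size, with an integer total $y(h)$ at each vertex $h$. There are random integer weights $Y$ with the same totals, with $\E Y=y$ and $|Y_e-y_e|<1$, such that the following hold.
\begin{enumerate}[(a)]
\item For a vertex $h$ and fixed symmetric matrices $M_e$ $(e\ni h)$, whp
\[
\Big\|\sum_{e\ni h}(Y_e-y_e)M_e\Big\|=O(\kappa)\min\Big\{\Big\|\sum_eM_e^2\Big\|^{1/2},\ \max_e\|M_e\|\sqrt{1+y(h)}\Big\}.
\]
\item On a fixed subgraph of maximum degree at most $k$, whp $\|Y-y\|=O(\kappa\sqrt k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The vector $y$ is a convex combination of its integer roundings with the same totals. By taking limits we may assume that all weights are multiples of $2^{-J}$. For $i=J,\dots,1$, the edges whose current weight is an odd multiple of $2^{-i}$ form an even subgraph. Decompose it into cycles. Along each cycle add $2^{-i}$ and $-2^{-i}$ alternately, choosing between the two ways by a fair coin.

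A cycle through $h$ changes the sum in (a) by $\pm2^{-i}(M_e-M_f)$. Round $i$ involves each edge at most once, and involves at most $2^iy(h)$ edges at $h$. Freedman's inequality gives (a). In (b), a cycle contributes a matrix of norm at most $2^{1-i}$ supported on its own vertices, and at most $k$ cycles of a round contribute at any vertex.
\end{proof}

To round an integer multiple of an exact weighting, attach the slack edges of all copies $v^+$ to a new vertex and those of all copies $v^-$ to another. Join these two vertices by an edge that makes both totals integers. We call an application of (a) at these vertices \emph{concentration of the slack}.

The next result is a special case of the bipartite matching theorem of Delcourt and Postle.

\begin{thm}[\cite{DP}]\label{thm:DP}
Let $\delta>0$ and let $d$ be large in terms of $\delta$. Let $\mathcal H$ be a $3$-uniform hypergraph with codegrees at most $2$, and let $A$ be a vertex set meeting every edge exactly once. If the vertices of $A$ have degree at least $(1+\delta)d$ and all others have degree at most $d$, then some matching covers $A$.
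\end{thm}

We also use the theorem of Ghouila-Houri~\cite{GH}: a digraph on $N$ vertices with all in- and outdegrees at least $N/2$ is Hamiltonian.

\subsection{Hamilton cycles in expanders}

\begin{lem}\label{lem:balance}
Let $P$ be a nonnegative square matrix with row and column sums $1\pm\beta$ and $\sigma_2(P)\le1-\gamma$, where $\beta\le\gamma/10$. Then some doubly stochastic matrix has entries $(1\pm4\beta/\gamma)P_{uv}$.
\end{lem}

\begin{proof}
The Laplacian of the weighted bipartite graph of $P$ has second eigenvalue at least $1-\beta-\sigma_2(P)\ge\gamma/2$. So each set $U$ of at most half its vertices has boundary weight at least $\gamma|U|/4$. The errors inside $U$ add up to at most $\beta|U|$ in absolute value. The max-flow min-cut theorem gives the required correction.
\end{proof}

Let $y$ be a nonnegative $X\times Y$ matrix with positive row and column sums $a_v\le1$. Its \emph{gap} is $1-\sigma_2(N)$, where $N_{uv}=y_{uv}/\sqrt{a_ua_v}$. The gap is the best constant in the Poincar\'e inequality of the weighted bipartite graph. Hence it changes by a bounded factor if every entry does. By Cheeger's inequality, conductance $\phi$ implies gap at least $\phi^2/2$.

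The next lemma needs no independence between the sets $A$ and $B$.

\begin{lem}\label{lem:sample}
Suppose $y$ has entries at most $1/r$ and gap at least $\gamma$. Let $0<\sigma\le1$, $\pi=\sigma\min_va_v$ and $\beta\le\gamma/10$. There are positive semidefinite matrices $M_v$ with
\[
\Big\|\sum_{v\in X}M_v\Big\|\le1,\qquad\Big\|\sum_{v\in Y}M_v\Big\|\le1,\qquad\|M_v\|\le\frac1{r\pi^3\beta^2},
\]
and the following property. If $A\subseteq X$ and $B\subseteq Y$ are such that the sums of $M_v/(\sigma a_v)$ over $A$ and over $B$ have norm at most $1+\beta$, then the $A\times B$ matrix $\big(y_{uv}/(\sigma a_ua_v)\big)$ has $\sigma_2\le1-\gamma/2$.
\end{lem}

\begin{proof}
Write $N=N_0+N_1+N_2$. Here $N_0$ is the top term of the singular value decomposition, $N_1$ collects the other terms with singular value at least $\beta\pi$, and $\|N_2\|\le\beta\pi$. Let $w_v$ list the $v$-coordinates of the left or right singular vectors of $N_1$, and put $M_v=w_vw_v^{\sf T}$. Rows and columns of $N$ have squared Euclidean norm at most $1/(r\pi)$, so $\|w_v\|^2\le1/(r\pi^3\beta^2)$.

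The new matrix arises from $N$ by restricting to $A\times B$ and dividing row or column $v$ by $\sqrt{\sigma a_v}$. This turns $N_0$ into a matrix of rank at most one, $N_1$ into one of norm at most $(1+\beta)(1-\gamma)$, and $N_2$ into one of norm at most $\beta$.
\end{proof}

\begin{lem}\label{lem:ham}
Let $P$ be a doubly stochastic matrix on a set $V$ of size $N\le n$, with entries at most $1/r$ and $\sigma_2(P)\le1-\gamma$. If $0<\alpha<1$ and $\kappa/(\gamma\alpha)\prec r$, then the digraph of $P$ has a random Hamilton cycle whose adjacency matrix $F$ satisfies $\|\E F-P\|_1\le\alpha$.
\end{lem}

\begin{proof}
Put $L=\lceil\kappa/\gamma\rceil$ and choose $\rho$ with $L/\alpha\prec1/\rho\prec r$. Any product of at least $L$ matrices, each equal to $P$ or $P^{\sf T}$, has all entries $(1+o(1))/N$.

\emph{Connecting.} Let $W$ be $\xi$-sparse, where $\rho\le\xi\le L^{-3}$. Suppose we are given requests, each consisting of two possibly equal ends in $W$ and a pattern of forward and backward steps of length between $3L$ and $5L$. Suppose that at most two patterns occur and that each vertex is an end at most twice. We claim that the requests can be met by random walks whose inner vertices are all distinct and outside $W$. Moreover, each vertex is an inner vertex with probability $O(L\xi)$, and whp $W$ together with the inner vertices is $O(L\xi)$-sparse.

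To see this, treat the requests in turn. Sample the random walk with the given pattern, conditioned on its ends. If we ignore $L$ consecutive steps, the law of the rest is at most twice that of two independent free walks from the ends. So two given inner positions coincide with probability at most $2/r$. While the used set is $O(L\xi)$-sparse, a given inner position lies in it with probability $O(L\xi)$. Thus the walk is acceptable with probability at least $1/2$, and we condition on this. For a fixed pattern and position, the probabilities of visiting a given vertex add up over all requests to $O(\xi)$, because $W$ is sparse and $P$ is doubly stochastic. Freedman's inequality now maintains the sparsity, which proves the claim.

\emph{Switches.} Let $j$ be even. Take distinct vertices $x_i,y_i$ $(i\in\mathbb Z_j)$, arcs $x_iy_i$ and $x_iy_{i+1}$, and internally disjoint directed paths from $y_i$ to $x_{i+1}$ for $i\ne0,1$. With the arcs $x_iy_i$, these paths form two \emph{strands}, from $x_1$ to $y_1$ and from $x_2$ to $y_0$. With the arcs $x_iy_{i+1}$, they form two strands on the same vertex set, from $x_1$ to $y_0$ and from $x_2$ to $y_1$. So if the strands lie on different cycles of a cycle factor, toggling the switch merges those cycles.

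Put $w=\lfloor\rho N\rfloor$. Choose random disjoint sets $S,S'$ of size $w$, and $w-1$ further random vertices. A first use of the claim gives a closed alternating walk through each of the latter vertices. A second use completes these walks to $w-1$ switches and joins their strands into $w$ disjoint paths from $S$ to $S'$, called \emph{wires}. Wire $i$ contains the second strand of switch $i-1$ and the first strand of switch $i$, whenever these exist. The last connection of each wire may be given either of two consecutive lengths. We can therefore arrange that the vertex set $U$ of the wires satisfies $N-|U|=Jw$ for an integer $J$. The set $U$ is $O(L^2\rho)$-sparse, and it contains each vertex with probability $O(L^2\rho)$.

\emph{Layers.} Partition $V\setminus U$ uniformly at random into sets $V_1,\dots,V_J$ of size $w$. Consider the blocks of $(N/w)P$ on $S'\times V_1$, on $V_i\times V_{i+1}$, and on $V_J\times S$. By Freedman's inequality and Lemma~\ref{lem:sample}, whp each block has sums $1\pm O(L^2\rho)$ and $\sigma_2\le1-\gamma/2$. Apply Lemma~\ref{lem:balance}, and sample from each block a perfect matching with the resulting marginals. Together with the wires we obtain a cycle factor in which every cycle contains a wire. Go through the switches, toggling each one whose strands currently lie on different cycles. The result is a Hamilton cycle.

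Two vertices outside $U$ lie in consecutive layers with probability at most $1/(J-1)$. So $uv$ is used between two layers with probability at most $(1+\alpha/4)P_{uv}$. All other arcs have an end in $U$, and they contribute at most $\alpha/4$ to each row and column of $\E F$. As $\E F$ and $P$ are both doubly stochastic, the lemma follows.
\end{proof}

\subsection{Correcting a weighting}

Let $x$ be an exact weighting with arc weights $O(1/p)$, and let $A$ be the symmetric matrix of arc weights on the set of copies. For a function $\varphi$ on the copies, let $\nabla\varphi(e)$ be the sum of $\varphi$ over the ends of $e$. Put $\cL=I+A$ and
\[
\cE(\varphi)=\sum_ex_e\nabla\varphi(e)^2=\langle\varphi,\cL\varphi\rangle,\qquad\|\varphi\|_*^2=\cE(\varphi)+\mu\|\varphi\|_2^2,
\]
where $\mu\ge1/p$ will be specified. Multiplying each $x_e$ by $1-\nabla\psi(e)$ subtracts $\cL\psi$ from the vector of totals. Since $\varphi(c)=\sum_{e\ni c}x_e\nabla\varphi(e)-(A\varphi)(c)$, the Cauchy--Schwarz inequality gives
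\begin{equation}\label{eq:point}
|\varphi(c)|=O(\|\varphi\|_*).
\end{equation}
The function $\varphi_c=(\cL+\mu)^{-1}\mathbf 1_c$ satisfies $\|\varphi_c\|_*^2=\varphi_c(c)$. By~\eqref{eq:point}, therefore, $\|\varphi_c\|_*=O(1)$.

\begin{lem}\label{lem:star}
Suppose each vertex $u$ \emph{owns} a set $S_u$ of arcs at $u$, of weight at most $\alpha\le\kappa^{-20}$, and these sets are disjoint. Let $\xi_e\in[0,1/z]$ be random factors of mean one, independent for different owners, and put $\xi_e=1$ on all other edges. Then there is a random weighting $y$, with $\E y=x$ up to a negligible error, such that whp
\[
y_e=(1\pm O(\kappa\sqrt\alpha))\,\xi_ex_e\quad\text{and}\quad y(c)=1\pm O(\kappa^5\sqrt\alpha/p)
\]
for all edges $e$ and copies $c$.
\end{lem}

\begin{proof}
Take $\mu=\kappa^4/p$ and split the vertices at random into $V_1$ and $V_2$. By~\eqref{eq:point}, the contribution of $S_u$ to $\cE(\varphi)$ is $O(\alpha+\kappa^{-4})\|\varphi\|_*^2$. So by the matrix Freedman inequality, whp $\|\cdot\|_*^2$ changes by at most a constant factor under each of two modifications. The first deletes the arcs owned by $V_1$. The second deletes those owned by $V_2$ and multiplies those owned by $V_1$ by their factors.

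In a first round, multiply the arcs owned by $V_1$ by their factors, and let $b$ be the resulting change in the totals. Define $\cL'$ like $\cL$, as the operator of the form $\cE$, but using only the edges not owned by $V_1$. Put $\psi=(\cL'+\mu)^{-1}b$, and multiply the weight of each such edge by $1-\nabla\psi(e)$. The totals are now $1+\mu\psi$, and $\E\psi=0$. The function $\varphi=(\cL'+\mu)^{-1}\mathbf 1_c$ satisfies $\|\varphi\|_*=O(1)$ as above, and
\[
\psi(c)=\sum_{u\in V_1}\ \sum_{e\in S_u}(\xi_e-1)x_e\nabla\varphi(e).
\]
The term of $u$ has square $O(\alpha)\sum_{e\in S_u}x_e\nabla\varphi(e)^2$, and these bounds add up to $O(\alpha)$. Hence whp $|\psi(c)|=O(\kappa\sqrt\alpha)$.

In a second round do the same for $V_2$, starting from the current weights. The second modification above supplies the comparison of norms needed in this round.
\end{proof}

\begin{lem}\label{lem:plant}
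Let $T\prec p$ and $\delta\le p^{-0.9}$. Consider an ordered family of \emph{objects} $\lambda$, each a set of at most $2T$ edges with no common ends. Select each object independently with probability $q_\lambda$, where $\sum_{\lambda\ni e}q_\lambda\le\delta x_e$ for every edge $e$. In order, \emph{keep} each selected object that shares no copy with an object kept earlier. Let $W$ be the set of copies covered by kept objects.

Then whp the copies of selected objects have weight at most $p^{-0.8}$ at every copy. Moreover, whp the edges avoiding $W$ have a weighting $(1\pm p^{-0.1})x_e$ with totals $1+b(c)$, where $|b(c)|\le p^{-0.1}$. Setting $b=0$ on $W$, we have $\E|b(c)|\le p^{-1.02}$.
\end{lem}

\begin{proof}
The first assertion follows from Freedman's inequality. Put $q_e=\sum_{\lambda\ni e}q_\lambda$ and $\pi(c)=\sum_{e\ni c}q_e\le\delta$. Let $b_e=-\sum_{c\in e}A\mathbf 1_c$ and $b_\lambda=\sum_{e\in\lambda}b_e$, and put
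\[
B=\sum_{\lambda\text{ selected}}b_\lambda+A\pi.
\]
Then $\E B=0$. We have $\langle b_e,\varphi\rangle=\nabla\varphi(e)-\sum_{c\in e}(\cL\varphi)(c)$, and hence $\sum_ex_e\langle b_e,\varphi\rangle^2=O(\cE(\varphi))$. Thus $\langle B,\varphi\rangle$ has variance $O(\delta T)\cE(\varphi)$, and each object changes it by $O(T\|\varphi\|_2/\sqrt p)$.

Take $\mu=p^{-2/3}$ and $\psi=(\cL+\mu)^{-1}B$, so that $\psi(c)=\langle B,\varphi_c\rangle$. Since $\|\varphi_c\|_*=O(1)$, we get $\E|\psi(c)|\le p^{-0.44}$, and whp $|\psi(c)|\le p^{-0.15}$. Give each edge the weight
\[
x_e\big(1+\nabla\pi(e)-\nabla\psi(e)\big)-q_e=(1\pm O(p^{-0.15}))x_e.
\]
The totals become $1-\sum_{\lambda\text{ selected}}b_\lambda+\mu\psi$. Now delete the edges meeting $W$. The error at a remaining copy $c$ has three parts: $\mu\psi(c)$, the weight at $c$ of the selected objects that were not kept, and $O(p^{-0.15})$ times the weight of $W$ at $c$. Their expected absolute values are $O(p^{-1.1})$, $O(T\delta^2)$ and $O(p^{-0.15}\delta)$.
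\end{proof}

In the last two lemmas, some vertices are declared to be \emph{ports} and some copies are declared to be \emph{free}.

\begin{lem}\label{lem:absorb}
Let $y$ be a weighting with totals $1+b(c)$, where $|b|\le\beta=o(1)$, and let $A$ be its symmetric matrix of arc weights. Suppose each port copy has slack at least $1/3$. Suppose each other copy has slack $o(1)$ and has weight at least $\ve_0/4$ on arcs to free copies. Then $y$ can be made exact by multiplying arc weights by $1\pm O(\beta)$, changing the slack of port copies, and increasing the slack of each free copy $c$ by $O\big(\sum_{i=0}^3(A^i|b|)(c)\big)$.
\end{lem}

\begin{proof}
Ignore port copies until the end, when their slack is adjusted. First, each copy with total above $1$ scales down its arcs. All totals are then at most $1$, with deficits $O(|b|+A|b|)$. Next, each non-free copy $u^+$ scales up its arcs to reach total $1$. Each copy $v^-$ that now exceeds $1$ scales down its arcs to free copies until its total is $1$. Repeat these two operations with the signs exchanged; this preserves the totals already equal to $1$ on the positive side. Only free copies still have deficits, and we put these on their slack edges.
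\end{proof}

\begin{lem}\label{lem:repair}
Give weight $1/p$ to each arc of a digraph with in- and outdegrees at most $p$. Let $F$ be a vertex set of weight at least $\ve_0/4$ at each non-port copy. Suppose some non-port vertices of $F$ each have one copy marked as a \emph{hole}, and that these vertices form an $\alpha$-sparse set, where $\kappa^3/p\le\alpha=o(1)$. Then whp we can choose at random vertex-disjoint arcs inside $F$, one at each hole, whose other ends form an $O(\alpha)$-sparse set. A vertex $w$ is such an end with probability at most a constant times the weight of the marked vertices at $w^+$ and $w^-$.
\end{lem}

\begin{proof}
For each hole in turn, choose uniformly an arc to a vertex of $F$ that is neither marked nor already chosen. While the chosen set is $O(\alpha)$-sparse there are at least $\ve_0p/8$ choices. This gives the probability bound, and Freedman's inequality maintains the sparsity.
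\end{proof}

We call this operation \emph{repairing the holes}. Both ends of each chosen arc become \emph{used}.

\section{Proof of Theorem~\ref{thm:main}}

If $\Delta(G)$ is even, increasing it by one does not change the bound. So let $\Delta=2k+1\ge\Delta(G)$. Take $\Delta+1$ disjoint copies of $G$, and add a $(\Delta-d_G(v))$-regular graph on the copies of each vertex $v$. This changes $\log n$ by a bounded factor. We may therefore assume that $G$ is $\Delta$-regular, with $k$ as in Section~2. We must find $k+1$ linear forests.

\medskip\noindent\textbf{The subgraph $M$.}
By the Gallai--Edmonds theorem~\cite{LovP} and Hall's theorem (compare~\cite[Section 2.2]{GS}), $G$ has a matching with the following property. Its uncovered vertices lie in disjoint factor-critical sets, each having fewer than $\Delta$ outgoing edges and none of them in the matching. Each such set has more than $\Delta$ vertices. So we may choose its uncovered vertex $v$, and a neighbor $u$ of $v$, to have no neighbors outside the set. Add each such edge $uv$ to the matching. We obtain a spanning subgraph $M$ whose components are paths with one or two edges. Call these vertices $u,v$ \emph{special}. Every vertex has at most two special neighbors.

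\medskip\noindent\textbf{Near-cliques.}
A \emph{core} is a nonempty set of at most $(2+4\ve)k$ vertices, each of which has at most $\ve_1k$ neighbors outside the set. Take a maximal family of disjoint cores. Enlarge each core by the $O(\ve_1k)$ outside vertices that have at least $(1-z)\Delta$ neighbors in it. The resulting disjoint sets are the \emph{near-cliques}. Their vertices are the \emph{ports}, and the vertices of the chosen cores are the \emph{core ports}.

\medskip\noindent\textbf{The digraph $D$.}
At each vertex pair up the edges of $G-E(M)$, leaving at most one unpaired. At a non-port, pair edges to the same near-clique as far as possible. At a port, pair edges leaving its near-clique as far as possible. Orient along the resulting trails, and then delete the arcs inside near-cliques. Call this digraph $D$. Each non-port copy has degree $k$, or degree $k-1$ at a special vertex.

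\medskip\noindent\textbf{Reserved vertices.}
\emph{Reserve} each component of $M$ independently with probability $28\ve_0$. In each reserved component choose at random one end, one copy of that end, and one of seven \emph{classes}. This copy is \emph{free} in that class. A vertex is \emph{blocked} if it is a port, is special, or lies in a reserved component. An arc is \emph{clear} if neither end is blocked.

Give the arcs of $D$ weight $1/k$. Whp each non-port copy has weight $\ve_0+o(1)$ on arcs to the free copies of each class. Also, whp the blocked non-ports form a $30\ve_0$-sparse set, and at most $30\ve_0|Q|$ vertices of each near-clique $Q$ lie in reserved components. Fix such a choice. Arcs chosen in repairs will be moved to $M$. They always form a matching on vertices with a free copy, so they keep $M$ a linear forest.

\medskip
Let $D'\subseteq D$, give its arcs weight $1/r$ where $z^4k\le r\le k$, and assign three of the classes to it. We call $D'$ \emph{$r$-tame} if the following hold.
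\begin{enumerate}[(D1)]
\item Each non-port copy has degree $r$ or $r-1$. The degree is $r$ if its vertex has a free copy in one of the three classes.
\item Each port copy has arc weight at most $1/3$. The arc weights at the copies of a near-clique add up to at most $\sqrt{\ve_1}k$.
\item Each non-port copy has weight at least $\ve_0/2$ on arcs to the free copies of each of the three classes. The blocked non-ports form a $40\ve_0$-sparse set.
\item No nonempty set $U$ with $|U|\le(2+3\ve)k$ spans arcs of total weight at least $(1-\ve_2)|U|$.
\end{enumerate}
Theorem~\ref{thm:main} will follow from the next two statements.

\begin{thm}\label{thm:outside}
Let $D'$ be $r$-tame. Its arcs can be partitioned into $r$ \emph{colors}, each with in- and outdegrees at most one, and a matching on vertices that have a free copy in its three classes. Moreover, there is a family $\cO$ of arc-disjoint monochromatic paths and cycles, containing all monochromatic cycles, such that the following hold.
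\begin{enumerate}[(a)]
\item Each $O\in\cO$ has $n_O\ge T/2$ clear arcs, and each vertex $v$ satisfies
\[
\sum_{O\ni v}\frac1{n_O}\le\frac r{(2+2\ve)k}+o(1).
\]
\item Each color meets each near-clique in $o(k)$ vertices.
\item Suppose that $b\ge k/2$ arcs of $D'$ leave a near-clique $Q$, and that $Q$ has weight at most $1-z/2$ at every non-port copy. Then at least $\kappa^{3/2}b/k$ colors contain an \emph{exit} of $Q$. An exit is a path without inner ports that starts at a vertex of $Q$ of degree one in its color, and that either belongs to $\cO$ or ends at a vertex of degree one in another near-clique.
\end{enumerate}
\end{thm}

Put $k_0=\lfloor z^3k\rfloor$.

\begin{lem}\label{lem:inside}
Let $J$ be a graph on a set $Q$ of $N=(2\pm5\ve)k$ vertices with $\delta(J)\ge(1-2z)N$. Let $Z\subseteq Q$ have size $(1\pm0.1)zN$, and suppose every vertex has at least $0.9|Z|$ neighbors in $Z$. For $1\le c\le k$ let $f_c:Q\to\{0,1,2\}$, let $\Lambda_c$ be a perfect matching of new edges on $f_c^{-1}(1)$, and call $S_c=\{v:f_c(v)<2\}$ the \emph{support} of $c$. Suppose that
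\begin{enumerate}[(i)]
\item $\sum_cf_c(v)=d_J(v)$ for every $v$;
\item each support has size at most $z^2k$, and each vertex lies in at most $3zk$ supports;
\item for $c\le k_0$ we have $S_c\setminus Z=\{a_c\}$ and $f_c(a_c)=1$, where the $a_c$ are distinct.
\end{enumerate}
Then, after the vertices $a_c$ are suitably permuted among the first $k_0$ colors, $E(J)$ has a partition $E_1,\dots,E_k$ such that each $E_c\cup\Lambda_c$ is a single cycle with vertex set $\{v:f_c(v)>0\}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:outside} and Lemma~\ref{lem:inside}]
We proceed in four steps.

\medskip\noindent\textbf{Step 1: splitting $D$.}
Let $Z$ contain all ports that are not core ports, and each core port independently with probability $z$. Whp $Z\cap Q$ has the size and the neighborhoods required in Lemma~\ref{lem:inside}, for every near-clique $Q$.

Let $x$ be the exact weighting with weight $1/k$ on the arcs of $D$. Move the weight of arcs between two core ports to the slack edges of their ends. Let each core port own its remaining arcs, with factor $1/z$ if it lies in $Z$ and factor $0$ otherwise. Apply Lemma~\ref{lem:star} with $\alpha=\ve_1$, and then Lemma~\ref{lem:absorb} with the first class. We obtain an exact weighting $y_1\le2x/z$ on the arcs of $D$, which vanishes on the arcs at ports outside $Z$. Its slack at free non-port copies is $o(1/k)$.

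Round $k_0y_1$ by Lemma~\ref{lem:round} to get a subdigraph $D_1$. Its non-port copies have degree $k_0$ or $k_0-1$. Call a non-port free copy of degree $k_0-1$ a hole. By concentration of the slack, the holes form an $o(1)$-sparse set. Repair them in $D-E(D_1)$, and let $D_2$ be what remains. Assign three of the six other classes to each $D_i$.

We claim that $D_1$ is $k_0$-tame and $D_2$ is $(k-k_0)$-tame. Conditions (D1)--(D3) follow from the construction, concentration over $Z$, and Lemma~\ref{lem:round}(a).

For (D4), put $y_2=(kx-k_0y_1)/(k-k_0)$, with $x$ the original weighting. Suppose $U$ violates (D4) in $D_i$. By Lemma~\ref{lem:round}(b), $U$ spans $y_i$-weight at least $(1-2\ve_2)|U|$. So it contains $O(\ve_2)|U|$ ports, and we delete them. The arcs leaving $U$ then have $y_i$-weight $O(\ve_2)|U|$. On arcs avoiding core ports we have $y_i\ge x/2$. At each non-port copy, the $y_i$-weight of the core ports is at least half their $x$-weight minus $O(\kappa/\sqrt k)$. Hence $O(\ve_2k)|U|$ arcs of $D$ leave $U$, and so $O(\ve_2k)|U|$ edges of $G$ do. Delete the $O(\ve_2/\ve_1)|U|$ vertices with more than $\ve_1k/2$ neighbors outside $U$. What remains is a core containing no port, contrary to maximality. This proves the claim.

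Every near-clique $Q$ has weight at most $1-z/2$ at each non-port copy in $D_2$, by its definition and the choice of orientation. Define its \emph{deficit} as $j=\Delta+1-|Q|$. At least $j|Q|$ edges of $G$ leave $Q$. At most $|Q|+1$ of them lie in $M$, and the orientation directs half of the others outwards, up to an error of one. By concentration of the slack, $D_1$ takes at most a $2z^2$ fraction of these arcs plus $O(\kappa\sqrt k)$. Repairs take at most $30\ve_0|Q|$. So if $j\ge2$, at least $jk/3$ arcs of $D_2$ leave $Q$.

Apply Theorem~\ref{thm:outside} to $D_1$, using colors $1,\dots,k_0$, and to $D_2$, using colors $k_0+1,\dots,k$. Let $\cO$ be the union of the two families. A near-clique of deficit $j\ge2$ has exits in at least $\kappa^{3/2}j/3$ colors $c>k_0$.

\medskip\noindent\textbf{Step 2: cutting the members of $\cO$.}
Give each component of $M$ an independent uniform height in $[0,1]$, and label its ends head and tail at random. Put $\delta=\ve/100$. Call a clear arc \emph{ascending} if its ends are the head of one component and the tail of another whose height is larger by at most $\delta$. This has probability $(\delta-\delta^2/2)/2$. Given the choices for the component at one end, it has probability at most $\delta/2$.

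Retain each ascending arc of $O\in\cO$ independently with probability $2\kappa^3/(\delta n_O)$. By Theorem~\ref{thm:outside}(a), whp each $O$ retains at least $(1-\ve/50)\kappa^3$ arcs, and each vertex meets at most $(1-\ve/2)\kappa^3$ retained arcs. Apply Theorem~\ref{thm:DP} to the triples $\{O,u,v\}$, where $uv$ is a retained arc of $O$. We get a matching consisting of one arc from each $O$. Remove these arcs from their colors.

Colors $1,\dots,k$ are now linear forests. The edges of $M$, the repair arcs and the arcs just removed form color $k+1$. It is a linear forest, since heights increase along the removed arcs and these avoid all reserved components. Uncolor the edges of $M$ inside near-cliques. From now on we ignore orientations. Exactly the edges inside near-cliques remain to be colored.

\medskip\noindent\textbf{Step 3: completing color $k+1$.}
Treat the near-cliques $Q$ in turn. All but at most $31\ve_0|Q|$ vertices of $Q$ have degree at most one in color $k+1$. Form one node for each maximal path of this color, possibly trivial, that has both ends in $Q$. Pair up the paths with exactly one end in $Q$ and form a node for each pair. If one such path is left over, make it a node as well.

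Give each node an entry and an exit vertex among its ends in $Q$. There are at least $|Q|/3$ nodes, and each vertex has at most $2z|Q|$ non-neighbors in $Q$. So the theorem of Ghouila-Houri joins the nodes in a single cycle. Delete one new edge of this cycle, incident with the leftover node if there is one, and give the other new edges color $k+1$. This color remains a linear forest. Now $e_*(Q)\in\{1,2\}$ vertices of $Q$ have degree one in it, and all others have degree two.

\medskip\noindent\textbf{Step 4: completing the other colors.}
For $c\le k$ define a multigraph $\Gamma_c$ on the near-cliques and one more vertex $\infty$. It has an edge for each nontrivial maximal path of color $c$ with an end at a port. An end at a port is attached to its near-clique, and any other end is attached to $\infty$. After Step~2, an exit of $Q$ gives an edge from $Q$ to a different vertex.

Put $e_c(Q)=1$ if $Q$ has odd degree in $\Gamma_c$, and $e_c(Q)=2$ otherwise. For each $c>k_0$, independently, rank the near-cliques at random, with $\infty$ lowest. Reset $e_c(Q)$ to $0$ if $Q$ has even degree and a neighbor of lower rank. Summing degrees over $Q$ shows that $\sum_ce_c(Q)\equiv|Q|-e_*(Q)\pmod2$. We claim that whp
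\[
\sum_ce_c(Q)\le|Q|-e_*(Q).
\]
The left side is at most $2k$ and the right side is at least $2k-j$, where $j$ is the deficit. For $j\le1$ the claim follows by parity. For $j\ge2$, each color with an exit has $e_c(Q)\le1$ with probability at least $1/2$, and there are at least $\kappa^{3/2}j/3$ such colors. This proves the claim. Increase some values $e_c(Q)$ with $c>k_0$ in steps of two, keeping them at most four, until equality holds.

Now assign a color $\tau(v)$ to each $v\in Q$ that has degree two in color $k+1$. Color $c$ should be assigned $e_c(Q)$ times, and only to vertices of degree zero in $c$. For $c\le k_0$ do this greedily, with one vertex $a_c\notin Z$ and the other, if any, in $Z$. The rest follows from Hall's theorem, since each vertex is excluded from at most $3zk$ colors and each color from $o(k)$ vertices.

For each $v\in Q$ with $\tau(v)=c$, add to $\Gamma_c$ an edge from $Q$ to $\infty$, attached at $v$. All degrees in $\Gamma_c$ are now even. By induction on the rank, $\Gamma_c$ is connected. Fix an Euler circuit of each $\Gamma_c$.

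Treat the near-cliques in turn. Let $J$ consist of the uncolored edges inside $Q$. Let $f_c(v)$ be two minus the degree of $v$ in color $c$, reduced by a further one if $\tau(v)=c$. The vertices with $f_c(v)=1$ correspond to the ends of edges of $\Gamma_c$ at $Q$. The segments of the Euler circuit between successive visits to $Q$ pair these vertices, and this pairing is $\Lambda_c$. The hypotheses of Lemma~\ref{lem:inside} hold; for (iii), recall that $D_1$ meets no port outside $Z$. Permuting the $a_c$ changes only the point at which an added edge to $\infty$ is attached.

Give $E_c$ color $c$. Its paths define new transitions at $Q$. Since $E_c\cup\Lambda_c$ is a single cycle, the new transitions again form an Euler circuit of $\Gamma_c$.

At the end all edges are colored, and each color has maximum degree two. A component of color $c\le k$ that contains an edge inside a near-clique is part of a circuit through $\infty$, so it is a path. All other components were paths already. Hence $\la(G)\le k+1$.
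\end{proof}

\section{Proof of Theorem~\ref{thm:outside}}

We reserve a sparse layered digraph $R$, remove random colors one at a time until the degree drops to $\ell$, and absorb the leftover using $R$. These three stages use the first, second and third class of free copies, respectively.

\subsection{The reserve and the hubs}

Place each vertex in a uniformly random layer in $\mathbb Z_m$. Give weight $m/r$ to the arcs of $D'$ that go from one layer to the next, and give slack to port copies only. Whp the totals are $1\pm\beta$, where $\beta=O(\kappa\sqrt{m/r})$, and Lemma~\ref{lem:absorb} applies. Multiply the resulting exact weighting by $s$ and round it to a subdigraph $R$. Since $s\beta=o(1)$, the non-port copies have degree $s$ or $s-1$ in $R$. Those of degree $s-1$ are free and form an $o(1)$-sparse set. Repair these holes in $D'-E(R)$, and call the remaining digraph $D''$. Its non-port copies have degree $p_0$ or $p_0-1$, where $p_0=r-s$.

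By Lemma~\ref{lem:round}(a), whp $R$ with weights $1/s$ satisfies (D2) and (D3) up to factors $1+o(1)$. So does $D''$ with weights $1/p_0$. If $b\ge k/2$ arcs of $D'$ leave a near-clique, then $R$ takes $O(smb/r+\kappa\sqrt k)=o(b)$ of them.

View $D''$ as a bipartite graph on the copies. Suppose some set $X$ of copies spans more than $\theta p_0|X|\log_2|X|$ arcs, and take a minimal such set. Comparing with both sides of a partition of $X$ shows that each cut of $X$ has at least $\theta p_0$ times as many arcs as its smaller side has copies. Call the arcs spanned by $X$ a \emph{hub}, remove them, and repeat as long as possible. Each hub has minimum degree at least $\theta p_0$ and gap at least $\theta^2/2$. Each copy lies in at most $1/\theta$ hubs.

The remaining arcs are \emph{thin}. Every vertex set $U$ spans at most $2\theta p_0|U|\log_2(2n)$ thin arcs. So the vertices can be ordered in such a way that each has at most $\kappa\theta p_0$ thin arcs to later vertices. We say that it \emph{owns} these arcs.

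\subsection{Choosing one color}

We construct $D''=D_{p_0}\supseteq D_{p_0-1}\supseteq\dots\supseteq D_\ell$. In $D_p$ each non-port copy has degree $p$ or $p-1$, and the degree is $p$ at unused vertices of the second class. Let $x=x^{(p)}$ be the exact weighting that gives weight $1/p$ to the arcs of $D_p$. We maintain the following.
\begin{enumerate}[({I}1)]
\item At each copy, the weight of each of the following sets of arcs is within $\eta$ of its initial value: all arcs; the arcs of any one hub; the arcs owned by its vertex; the arcs to blocked non-ports; the arcs to any one near-clique; and the arcs to free copies of the second class.
\item The matrix of each hub is within $\eta$ of its initial value in operator norm.
\item The used vertices of the second class form an $(\ve_0/10)$-sparse set.
\end{enumerate}
In this subsection, ``free'' means free in the second class and unused. Assuming (I1)--(I3), we construct a random color $F\subseteq D_p$.

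\medskip\noindent\textbf{Step 1: excluding thin cycles.}
Each vertex chooses one of its copies at random. Its owned arcs at that copy get factor $2$, and its other owned arcs get factor $0$. Apply Lemma~\ref{lem:star} with $\alpha=2\kappa\theta$, and then Lemma~\ref{lem:absorb}. The hypotheses of the latter hold whp by (I1), (I3) and concentration. We obtain an exact weighting $y$. On hub arcs $y=(1\pm\theta^{1/3})x$. On all arcs $\E y=(1\pm O(1/p))x$. Each free non-port copy has slack at most $\theta^{1/3}/p$.

The thin arcs of positive weight contain no directed cycle, because the earliest vertex of such a cycle would own both of its arcs. Let $X$ be the matrix of $y$ on thin arcs. Splitting $X$ according to which end is the owner gives $\|X\|=O(\sqrt{\kappa\theta})\le\theta^{1/3}$.

\medskip\noindent\textbf{Step 2: planting links and exits.}
We use two kinds of objects. In both, no copy may be repeated. The weight $w_\lambda$ of an object is the product of the $y$-weights of its edges.
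\begin{itemize}
\item A \emph{link} consists of a hub arc into a vertex $v_0$, a path $v_0\dots v_i$ of $0\le i\le\kappa$ thin arcs, and a hub arc or the slack edge at $v_i^+$. We put $q_\lambda=\theta^{-4}w_\lambda/k$.
\item An \emph{exit object} consists of the slack edge at $v_0^-$, where $v_0$ is a port, and a path $v_0\dots v_i$ with $1\le i\le T$ and no inner ports. Either $v_i$ lies in another near-clique and the slack edge at $v_i^+$ is included, or $i=T$, $v_T$ is not a port, and at most $T/10$ vertices of the path are blocked. We put $q_\lambda=\kappa^2w_\lambda/k$.
\end{itemize}
Since $y$ is exact, $\sum_{\lambda\ni e}q_\lambda=O(\theta^{-4}T/k)y_e$. Apply Lemma~\ref{lem:plant}, and then Lemma~\ref{lem:absorb}. We get kept objects covering a set $W$ of copies, and an exact weighting $y'$ on the other copies. On arcs $y'=(1\pm O(p^{-0.1}))y$. The slack of a free non-port copy has expectation $O(\theta^{1/3}/p)$, and whp it is $O(p^{-0.1})$. Kept exit objects of the second type, those ending at a non-port, give the paths of $\cO$.

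For a nonempty set $\cC$ of hubs, let $a(v)$ and $b(v)$ be the $y$-weights of the arcs of $\cC$ at $v^-$ and $v^+$, respectively. Put $\vol\cC=\sum_va(v)=\sum_vb(v)$. Call $\cC$ \emph{closed} if $\langle a,b\rangle\ge(1-\ve_2^3)\vol\cC$.

\begin{claim}\label{cl:link}
Whp, for each $\cC$ that is not closed, some kept link starts in $\cC$ and ends with an edge outside $\cC$.
\end{claim}

\begin{proof}
Start with an arc of $\cC$, counted with its weight, and follow the random walk given by $y$ until it takes an edge that is not thin. These walks have total weight $\vol\cC$. Those that end in $\cC$ have weight
\[
\sum_{i\ge0}\langle a,X^ib\rangle\le\langle a,b\rangle+2\theta^{1/3}\vol\cC,
\]
since $\|a\|_2^2,\|b\|_2^2\le\vol\cC$. Walks with more than $\kappa$ thin arcs have negligible weight, and walks repeating a copy have weight $O(\kappa^2/p)\vol\cC$. Whp the walks meeting a selected object have weight $O(\kappa p^{-0.8}/\theta)\vol\cC$.

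So links of the required kind, of total weight at least $\frac12\ve_2^3\vol\cC$, are still available when their turn comes. Each hub has volume at least $\theta^2p_0/2$, so their selection probabilities add up to at least $|\cC|/\theta$. The probability that this happens and none of them is selected is at most $e^{-|\cC|/\theta}$. There are at most $n^{2i}$ sets of $i$ hubs, and the union bound applies.
\end{proof}

\begin{claim}\label{cl:closed}
If $\cC$ is closed, then $\vol\cC\ge(2+2.9\ve)k$, and $a+b$ has total at most $101\ve_0\vol\cC$ on the blocked vertices.
\end{claim}

\begin{proof}
Put $\delta=\ve_2^{3/2}$ and $U=\{v:a(v)\ge1-\delta\}$. Then $U$ contains no port. Since $\sum_vb(v)(1-a(v))\le\delta^2\vol\cC$, the total of $b$ outside $U$ is at most $\delta\vol\cC$. Thus $(1-\delta)\vol\cC\le|U|\le\vol\cC/(1-\delta)$, and the total of $a$ outside $U$ is at most $2\delta\vol\cC$. So the arcs of $\cC$ inside $U$ have $y$-weight at least $(1-4\delta)|U|$.

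By Step~1 and (I2), their weight in $D'$ is at least $(1-\ve_2)|U|$. Hence $|U|>(2+3\ve)k$ by (D4). Finally, count the arcs of $\cC$ that enter blocked vertices of $U$. By (D3) and (I1), at most $50\ve_0|U|$ vertices of $U$ are blocked. Both assertions follow.
\end{proof}

\noindent\textbf{Step 3: rounding.}
For each hub, replace its arcs by two new vertices. Join one to the copies $u^+$ of the hub and the other to its copies $v^-$. Each new edge carries the $y'$-weight that the copy had in the hub. Join the two new vertices by an edge that rounds their common total up to an integer. Apply Lemma~\ref{lem:round} to this graph, together with the thin arcs and the slack edges.

Each copy outside $W$ now takes a thin arc, takes its slack edge, or is \emph{active} in one hub. The copies in $W$ take the edges of their objects, except that we release the hub arcs of kept links and make both ends of each such arc active in its hub. In every hub the two sides have equally many active copies.

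The arcs taken so far form vertex-disjoint paths, possibly trivial, that cover all vertices. Indeed, thin arcs contain no cycle, and exit objects start with a slack edge. Define a multidigraph on the hubs and a vertex $\infty$. Each of these paths gives an arc. Its tail is the hub in which the in-copy of the first vertex is active, and its head is the hub in which the out-copy of the last vertex is active. A slack edge counts as $\infty$. All indegrees equal outdegrees, so we may fix an Euler circuit in each component.

\medskip\noindent\textbf{Step 4: matching inside the hubs.}
Consider a hub, with $y$-weights $a_c\ge\theta/2$ at its copies. By (I1), (I2) and Step~1, its gap under $y$ is at least $\theta^2/4$. Let $A$ and $B$ be its sets of active copies on the two sides.

Apply Lemma~\ref{lem:sample} with $\sigma=1$ and $\beta=\eta^4$. Its hypothesis on $A$ and $B$ holds whp. Indeed, a copy outside $W$ is active with probability $(1\pm O(p^{-0.1}))a_c$, Lemma~\ref{lem:round}(a) controls the deviation, and Freedman's inequality bounds the contribution of $W$. For the same reasons, for each copy $u$ of the hub and each fixed $\varphi$ with $|\varphi|\le1$, whp
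\begin{equation}\label{eq:typ}
\sum_{v\text{ active}}\frac{y_{uv}\varphi(v)}{a_ua_v}=\sum_v\frac{y_{uv}\varphi(v)}{a_u}\pm\eta^4,
\end{equation}
where both sums run over the arcs of the hub at $u$. Taking $\varphi=1$ and using Lemma~\ref{lem:balance}, we find a doubly stochastic $A\times B$ matrix with entries $(1\pm\eta^3)y_{uv}/(a_ua_v)$ and $\sigma_2\le1-\theta^2/10$.

Treat the hubs in turn. Starting from a copy in $B$, follow the current Euler circuit until it next returns to the hub, which it does at a copy in $A$. This identifies $B$ with $A$. Lemma~\ref{lem:ham} with $\alpha=\eta^3$ gives a Hamilton cycle under this identification, that is, a perfect matching between $A$ and $B$. Add this matching to the color, and use it as the new set of transitions at the hub. The result is again an Euler circuit. When all hubs have been treated, we have the color $F$.

\begin{claim}\label{cl:color}
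We have $\|\E F-x\|_1\le\eta^2$, and each thin arc lies in $F$ with probability at most $2/p$. Whp every cycle of $F$ has at least $(2+2\ve)k$ clear arcs, and $F$ meets each near-clique in $o(k)$ vertices.
\end{claim}

\begin{proof}
Thin arcs are used with probability $(1\pm O(p^{-0.1}))x_e$. Now fix $y$ and a copy $u$ of a hub. It is active with probability $a_u\pm O(p^{-0.1})$. By Lemma~\ref{lem:ham} and~\eqref{eq:typ}, the expectation of $\sum_vF_{uv}\varphi(v)$ over this hub is $\sum_vy_{uv}\varphi(v)\pm O(\eta^3)$. Taking $\varphi$ to be the sign of the discrepancy bounds the $\ell_1$-error by $O(\eta^3)$. Summing over at most $1/\theta$ hubs and averaging over $y$ gives the first assertion.

The component containing $\infty$ yields only paths. Any other component is a set $\cC$ of hubs and yields one cycle. No kept link leaves $\cC$, so $\cC$ is closed by Claim~\ref{cl:link}. By Lemma~\ref{lem:round}(a), applied to each hub, the cycle has $(1-o(1))\vol\cC$ hub arcs, and at most $102\ve_0\vol\cC$ of them have a blocked end. Claim~\ref{cl:closed} gives the required number of clear arcs. The last assertion follows from (D2), (I1) and concentration of the slack.
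\end{proof}

\subsection{Iterating}

A non-port copy missed by $F$ either has degree $p-1$ in $D_p$ or is free. In the latter case it is a hole. Each vertex has a hole with probability $O(\theta^{1/3}/p)$, and whp the holes form a $p^{-0.05}$-sparse set. Delete $F$ from $D_p$ and repair the holes. The result is $D_{p-1}$, and it has the required degrees.

Apart from the repairs, which remove at most one arc at each vertex during the whole process, we have
\[
x^{(p-1)}-x^{(p)}=\frac{x^{(p)}-F}{p-1}.
\]
By Claim~\ref{cl:color} and Freedman's inequality, whp each quantity in (I1) and (I2) changes in total by $O(\eta^2\log k+\kappa/\sqrt\ell)<\eta$.

For (I3), the weight of the used set at a copy changes for two reasons. The change of $x$ is bounded as above. The newly used vertices add weight $O(p^{-0.05})$, with conditional expectation $O(\theta^{1/3}/p)$ by Lemma~\ref{lem:repair}. Whp these additions total $o(1)$. So the process reaches $D_\ell$.

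In each color, the exit objects through a given non-port have total weight at most one, as is seen by following the walk backwards to the first port. So whp each non-port lies on $O(\kappa^2)$ paths of $\cO$, and the same holds for ports. Each such path has at least $T/2$ clear arcs. These paths therefore contribute $o(1)$ to the sum in~(a). The cycles found so far contribute at most $r/((2+2\ve)k)$.

We now prove (c), using the first $p_0/100$ colors. First we check that arcs leaving $Q$ of weight at least $b/(4k)$ remain available throughout these colors. A copy in $Q$ of initial degree at least $\theta p_0$ keeps at least half its weight, by (I1). The other copies in $Q$ meet only thin arcs. Each of these arcs is used with probability at most $2/p$ per color, and whp a color uses $O(\theta k)$ of them. So whp at most $b/10$ of them are used in total. Repairs take at most $30\ve_0|Q|$ more.

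Whp Step~1 preserves half of this weight, since each vertex owns weight $O(\kappa\theta)$. Whp it also leaves $Q$ with weight at most $1-z/4$ at each non-port copy.

Start the random walk given by $y$ with an arc leaving $Q$. With probability at least $z/4$ it does not return to $Q$ at the next step. From its second step on, it is at any given vertex with probability $O(1/k)$. So by (D2), each later step enters $Q$ with probability $O(\sqrt{\ve_1})$, which is $o(1/T)$. Within $T$ steps, it repeats a vertex or takes the slack edge of a non-port with probability $o(1)$. By Markov's inequality, it visits at least $T/20$ blocked non-ports with probability at most $1000\ve_0$. Every port copy has slack at least $1/2$.

It follows that the exit objects starting in $Q$ have total weight $\Omega(b/k)$. Their total weight is also $O(\sqrt{\ve_1}k)$, so their selection probabilities add up to $o(1)$. A selected object is kept with probability $1-o(1)$. Hence each of these colors contains an exit of $Q$ with conditional probability $\Omega(\kappa^2b/k^2)$. A Chernoff bound gives (c).

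\subsection{The last colors}

We cover $D_\ell$ with $t$ colors, using arcs of $R$. Add slack edges so that every copy has exactly $\ell$ edges in $D_\ell$. By K\"onig's theorem, these edges split into $\ell$ sets, each covering every copy once.

Give each of these sets its own $t/\ell$ colors, and distribute its edges among them as follows. Slack edges choose their colors independently and uniformly. The arcs form paths and cycles, so they split into three matchings. Treat these matchings in turn, and let each arc choose uniformly a color not yet used on an arc with a common vertex. Let $M_j$ be the set of edges of color $j$. Its arcs are vertex-disjoint. By symmetry $M_j$ covers each copy with probability exactly $\ell/t$, and these events have bounded dependence. Call a copy \emph{available} for $j$ if $M_j$ does not cover it. Whp each non-port copy has $(1-\ell/t)s\pm O(\kappa\sqrt s)$ available neighbors in $R$.

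For $j=1,\dots,t$ do the following. Contract the arcs of $M_j$, and place each resulting vertex in a random layer in $\mathbb Z_{m'}$. Consider the remaining arcs of $R$ that join available copies and go from one layer to the next. Give them weight $m'/((1-\ell/t)s)$, and give slack to port copies only. Whp the totals are $1\pm\beta'$, where
\[
\beta'=O\big(t/s+\kappa\sqrt{m'/s}\big).
\]
Apply Lemma~\ref{lem:absorb} with the unused copies of the third class. Round the $m'$ blocks between consecutive layers independently. The chosen arcs and the arcs of $M_j$ form color $j$. The holes form an $O(\beta')$-sparse set in $R$, and we repair them there. Since $t\beta'=o(1)$, the used vertices stay $o(1)$-sparse, and the procedure can continue.

After these $t$ colors, $D_\ell$ is exhausted and the rest of $R$ has in- and outdegrees at most $s+\ell-t$. By K\"onig's theorem, color each of its $m$ blocks properly with $s+\ell-t$ new colors. Permute these colors uniformly at random, independently in each block. The total number of colors is $(p_0-\ell)+t+(s+\ell-t)=r$.

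It remains to check (a) and (b) for the colors of this subsection. Let $h\in\{m',m\}$ be the number of layers of such a color. Each of its cycles passes through all $h$ layers. The first $h$ steps from a given vertex use independent blocks. At each step, the probability of entering a blocked non-port or a contracted arc is at most $50\ve_0$. The probability of continuing from a port is at most $1/2$.

So, except with probability $e^{-\Omega(h)}$, the walk either stops or meets at most $h/4$ blocked or contracted vertices. Hence whp every cycle has at least $h/3$ clear arcs. These cycles contribute $O(t/m'+s/m)=o(1)$ to the sum in (a). Finally, (D2) and the independence of the blocks give (b). \qed

\section{Proof of Lemma~\ref{lem:inside}}

In this section the implied constants are absolute. We first color all edges at $Z$. We then complete the colors $c>k_0$ at random, and apply Theorem~\ref{thm:KO} to what is left.

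\medskip\noindent\textbf{Step 1: the edges at $Z$.}
Choose distinct vertices $b_1,\dots,b_{k_0}$ outside $Z\cup\{a_1,\dots,a_{k_0}\}$. For each $c\le k_0$ in turn, temporarily replace $a_c$ by $b_c$ in $\Lambda_c$. Contract the edges of $\Lambda_c$ and apply the theorem of Ghouila-Houri to the uncolored edges. This gives a cycle through $\Lambda_c$ with vertex set $\{b_c\}\cup\{v\in Z:f_c(v)>0\}$. The theorem applies because $k_0$ and $|S_c|$ are much smaller than $|Z|$. Give the edges of $J$ on this cycle color $c$. Exactly one of them leaves $Z$, and it ends at $b_c$.

Call a vertex \emph{untouched} in color $c$ if it lies outside $S_c$ and meets no edge of color $c$. Give each remaining edge inside $Z$ a color $c>k_0$ in which both of its ends are untouched. Only $O(zk)$ colors are excluded for each edge.

Next treat the vertices $v\in Z$ in turn. Give $v$ one slot for each edge that it still needs in each color. By (i), the number of slots equals the number of uncolored edges at $v$, which is at least $N/2$. Allow an edge $vu$ to fill a slot of color $c$ if $u$ is untouched in $c$. Each edge is excluded from $O(zk)$ slots, and each slot from $O(zk)$ edges. By Hall's theorem all slots can be filled.

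For $c>k_0$, the colored edges and $\Lambda_c$ now form paths with ends in $Q'=Q\setminus Z$. No cycle arises, because each new edge had an untouched end. Replace each path by a new edge joining its ends, and update $f_c$, $\Lambda_c$ and $S_c$ on $Q'$. Now each support has size at most $5zk$, and each vertex lies in at most $6zk$ supports.

\medskip\noindent\textbf{Step 2: the colors $c>k_0$.}
Complete these colors in a uniformly random order. When $p$ of the $k$ colors remain incomplete, let $x$ be the adjacency matrix of the uncolored graph on $Q'$, divided by $2p$. Whp its row sums are always $1-O(z)$. Also, apart from the last $o(k)$ steps, whp each vertex lies in an $O(z)$ fraction of the supports of the remaining colors $c>k_0$. Those last steps change the quantities below by only $o(1)$.

Let $x_*$ be the matrix with all entries $1/|Q'|$. We maintain that $\|x-x_*\|\le\sqrt z$ and that every support is $4z$-sparse. Initially $\|x-x_*\|=O(z)$ and every support is $3z$-sparse.

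Let $c$ be the next color. Orient the edges of $\Lambda_c$ and contract them, and delete the vertices with $f_c=0$. The corresponding square submatrix of $x$ has sums $1\pm O(z)$ and $\sigma_2\le\sqrt z$. By Lemmas~\ref{lem:balance} and~\ref{lem:ham}, we can complete color $c$ to the required cycle at random.

Let $F$ be the symmetric adjacency matrix of the new edges, and average also over the choice of $c$. Then $\E F/2$ has entries $(1\pm O(z))x_{uv}$, up to an error $o(1)$ in $\|\cdot\|_1$. The matrix $x$ changes by $(x-F/2)/(p-1)$. Since $\sum_{k_0<p\le k}1/p=O(\log(1/z))$, Freedman's inequality gives two bounds. Whp $x$ moves in total by $O(z\log(1/z))$ in operator norm. Whp the weight of each support at each vertex moves by $O(z^2\log(1/z))$. As $z$ is small, both invariants persist.

\medskip\noindent\textbf{Step 3: the colors $c\le k_0$.}
The uncolored graph on $Q'$ now has degree $2k_0-1$ at the vertices $a_c$ and $b_c$, and degree $2k_0$ elsewhere. Its second singular value is at most $2\sqrt zk_0$. Add a vertex $\omega$ with arcs $a_c\omega$ and $\omega b_c$ for all $c\le k_0$.

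Orient each uncolored edge in each direction with probability $1/4$, and otherwise leave it unoriented. Whp the randomly oriented part has in- and outdegrees $k_0/2\pm O(\kappa\sqrt k)$ and second singular value at most $k_0/4$. Whp each set $U\subseteq Q'$ with $|U|\le|Q'|/2$ sends at least $k_0|U|/4$ unoriented edges to its complement. These cuts exceed the imbalances that have to be corrected, and all total degrees are even. So by the max-flow min-cut theorem, the orientation extends to a $k_0$-regular digraph $D^*$ on $N^*=|Q'|+1$ vertices.

The randomly oriented part gives the bipartite graph of $D^*$ constant conductance. By Cheeger's inequality, its adjacency matrix has $\sigma_2\le(1-\gamma)k_0$ for an absolute constant $\gamma>0$. Let $\tau N^*\le|S|\le(1-\tau)N^*$, and let $d_S(v)$ be the number of inneighbors of $v$ in $S$. Then
\[
\sum_vd_S(v)=k_0|S|\quad\text{and}\quad\sum_vd_S(v)^2\le(1-\gamma\tau)k_0^2|S|.
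\]
By the Cauchy--Schwarz inequality, at least $|S|+\nu N^*$ vertices have $d_S(v)\ge\nu N^*$, provided that $\nu$ is small in terms of $\tau$ and $z$. Thus Theorem~\ref{thm:KO} decomposes $D^*$ into $k_0$ Hamilton cycles.

Deleting $\omega$ leaves $k_0$ Hamilton paths of $Q'$. Each runs from one of the $b_c$ to one of the $a_{c'}$, and each of these vertices is an end exactly once. Give color $c$ to the path that starts at $b_c$, and let its other end play the role of $a_c$. Together with the edges colored in Step~1 and with $\Lambda_c$, this path forms the required cycle. \qed

\end{document}
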